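\documentclass[openany]{amsbook}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{section}{chapter}
\numberwithin{equation}{chapter}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ssim}{\mathrm{ss}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PGSO}{PGSO}
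\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\AI}{AI}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\std}{std}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\title{The Adjoint Lift for $\GL_3$ at Every Place}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Langlands functoriality for the adjoint representation of $\GL_3$: every unitary cuspidal representation of $\GL_3$ over a number field lifts to $\GL_8$, compatibly with the local Langlands correspondence at every place. Gan constructed a lift at almost all places for representations with a square-integrable finite component, and sketched the removal of that hypothesis. Our proof uses the stabilized trace formula twisted by triality, which is unconditional by Halleck-Dub\'e's weighted fundamental lemma. We construct test functions on which all the endoscopic terms are nonnegative, so that no local character identities are needed. It follows that the exponent $5/14$ towards the Ramanujan conjecture for $\GL_3$ can be lowered to $35/148$ at all places, and that every cusp form on $\GL_3$ satisfies the conjecture at a set of places of lower Dirichlet density greater than $1/2$.

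\medskip
\noindent\textsc{R\'esum\'e.} Nous \'etablissons le rel\`evement adjoint de $\GL_3$ \`a $\GL_8$ pour toute repr\'esentation cuspidale unitaire sur un corps de nombres, ainsi que sa compatibilit\'e \`a la correspondance de Langlands locale en toute place. La preuve repose sur un argument de positivit\'e dans la formule des traces tordue par la trialit\'e. On en d\'eduit l'exposant $35/148$ vers la conjecture de Ramanujan pour $\GL_3$, et la validit\'e de cette conjecture en un ensemble de places de densit\'e de Dirichlet inf\'erieure strictement plus grande que $1/2$.
\end{abstract}

\maketitle
\tableofcontents

\chapter{Introduction}

\section{What is proved here?}

The weighted fundamental lemma of Halleck-Dub\'e \cite{HD} was the last missing input to the stabilization of the twisted trace formula \cite{MW}. A main purpose of that formula is to prove cases of Langlands functoriality. We use it to prove in full the analogue for $\GL_3$ of the theorem of Gelbart and Jacquet \cite{GJ} for $\GL_2$. Nothing is assumed about the number field or about the local components of the cusp form. In particular, the result covers the Hecke--Maass forms for $\SL_3(\Z)$.

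We use \cite{MW} and Arthur's classification for even orthogonal groups \cite{Art}, and therefore also the preprints \cite{HD} and \cite{AGIKMS} which complete them. A bare citation in the heading of a statement means that the statement is quoted. A citation preceded by ``cf.'' means that we give a proof, modeled on the reference.

\section{The adjoint lift.}

Let $F$ be a number field, and let $\Ad:\GL_3(\C)\to\GL_8(\C)$ be the action by conjugation on matrices of trace zero. For an irreducible representation $\pi_v$ of $\GL_n(F_v)$, write $\phi(\pi_v)$ for its Langlands parameter.

\begin{theorem}[The adjoint lift]\label{thm.main}
Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_3(\A_F)$. There is a unique isobaric automorphic representation $\Ad(\pi)$ of $\GL_8(\A_F)$ such that
\[
\phi(\Ad(\pi)_v)\cong\Ad\circ\phi(\pi_v)\qquad\text{for every place $v$ of $F$.}
\]
It is an isobaric sum of unitary cuspidal representations.
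\end{theorem}

\section{The state of prior work.}

The closest earlier work is that of Gan \cite{Gan}, which continues the study of triality by Chenevier--Gan \cite{ChG}. The route to the adjoint lift is his. The group $\SL_3$ is a twisted endoscopic group for $\PGSO_8$ with its triality automorphism, and the corresponding map of dual groups $\PGL_3(\C)\to\Spin_8(\C)$ lifts $\Ad$. The other elliptic endoscopic groups are $G_2$ and $\SO_4$ (see also \cite{DPW}), so the stabilized trace formula has the shape
\begin{equation}\label{eqn.shape}
I^{\widetilde G}=\iota_1S^{G_2}+\iota_2S^{\SO_4}+\iota_3S^{\SL_3},\qquad \iota_j>0.
\end{equation}
One must show that the contribution of $\pi$ to the last term is not cancelled by the others. Gan does this when $\pi$ is square-integrable at some finite place, and obtains a lift which is correct at almost all places.

Gan also states that the local hypothesis can be removed by taking the other endoscopic groups into account. He sketches an argument, and defers details to work in progress with Shin and Takanashi on the classification for $G_2$. Thus the existence of a lift at almost all places was foreseen in \cite{Gan}, and we claim no priority for that assertion. What we contribute is a complete proof which needs no classification for $G_2$, the compatibility at every place, and Theorems \ref{thm.ram} and \ref{thm.density} below.

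\section{Positivity on the split torus.}

If $\pi$ is a principal series everywhere, no local test function can distinguish the terms of \eqref{eqn.shape}, since all three groups have the same split torus. We show instead that the terms have the same sign.

Localize \eqref{eqn.shape} at the Hecke eigenvalues of the desired lift. Except in a case which can be treated by hand, Rankin--Selberg theory eliminates the $\SO_4$-term, and reduces the other two stable distributions to traces on the discrete spectra of $G_2$ and $\SL_3$ (Chapter \ref{ch.semistable}). All that we use about these spectra is that multiplicities are nonnegative. In Chapter \ref{ch.local} we construct twisted test functions whose transfers to \emph{both} groups count Iwahori-fixed vectors, or $K$-types at a complex place. The right side of \eqref{eqn.shape} is then strictly positive. This works when $F$ is totally complex and $\pi$ has Iwahori-fixed vectors at all finite places.

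\section{Descent and the remaining places.}

Both conditions hold after a solvable base change. To descend, we need control of a lift at every finite place. In Chapter \ref{ch.weak} we show that any lift which is correct almost everywhere is correct at all finite places, up to the monodromy operator. The descent is carried out in Chapter \ref{ch.descent}. The monodromy operator and the archimedean parameters are then recovered from our choice of test functions.

\section{Consequences.}

A unitary generic representation $\pi_v$ of $\GL_3(F_v)$ is either tempered, in which case we put $\nu(\pi_v)=0$, or has parameter
\begin{equation}\label{eqn.nontemp}
\phi(\pi_v)=\chi_1|\cdot|_v^{\nu}\oplus\chi_1|\cdot|_v^{-\nu}\oplus\chi_2
\end{equation}
with $\chi_1,\chi_2$ unitary and $0<\nu=\nu(\pi_v)<1/2$. The Ramanujan conjecture predicts that the local components of cusp forms are tempered.

\begin{theorem}\label{thm.ram}
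For every unitary cuspidal $\pi$ on $\GL_3(\A_F)$ and every place $v$, finite or infinite,
\[
\nu(\pi_v)\le\frac{35}{148}=\frac14-\frac1{148}.
\]
\end{theorem}

The previous bound in this generality was $5/14$, due to Kim--Sarnak \cite[Appendix 2]{Kim} over $\Q$ and to Blomer--Brumley \cite{BB} over number fields. Gan obtains $\frac14-\frac1{130}$ at the unramified finite places, under his local hypothesis.

\begin{theorem}\label{thm.density}
For every unitary cuspidal $\pi$ on $\GL_3(\A_F)$, the set of places at which $\pi_v$ is tempered has lower Dirichlet density at least $14/27$. If $\Ad(\pi)$ is cuspidal, it has lower Dirichlet density at least $5/8$.
\end{theorem}

To our knowledge this set was only known to be infinite, by Ramakrishnan \cite{Ram04} over $\Q$ and by L.~Yang in general (see \cite[\S1]{Gan}).

Theorem \ref{thm.main} also gives the continuation and functional equation of the complete triple product $L$-function $\Lambda(s,\pi\times\pi^\vee\times\tau)=\Lambda(s,\tau)\Lambda(s,\Ad(\pi)\times\tau)$ for any cuspidal $\tau$ on any $\GL_n$, with the local factors of the Weil--Deligne representations at all places. Finally, it supplies the unrestricted adjoint lift assumed in the application to the strong Artin conjecture in \cite{Lap} and \cite[\S1]{Gan}.

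\section{Notation and standing facts.}

At a finite place, $q_v$ is the size of the residue field, and $\phi^{\ssim}$ is the semisimple representation of the Weil group $W_{F_v}$ obtained from a parameter $\phi$ by forgetting its monodromy operator. The Satake parameter of an unramified $\pi_v$ is $c(\pi_v)$. A representation is \emph{unitary isobaric} if it is an isobaric sum of unitary cuspidal representations. We use the following facts.

\begin{enumerate}[(F1)]
\item (\cite{JS}, \cite{Sha81}) An isobaric representation is determined by almost all of its components. For unitary cuspidal $\tau,\tau'$, the partial $L$-function $L^S(s,\tau\times\tau'^\vee)$ converges absolutely for $\re s>1$ and does not vanish at $s=1$. It has a pole there exactly when $\tau\cong\tau'$, and the pole is simple. The complete $L$-function satisfies a functional equation, and its local factors are those of the tensor product of the parameters \cite{HT}.

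\item The local components of a unitary isobaric representation are unitary and generic, so their exponents lie in $(-\frac12,\frac12)$. Tempered representations of $\GL_n(F_v)$ are generic. At a finite place, an irreducible generic representation is determined by $\phi^{\ssim}$.

\item (\cite{AC}, \cite{Hen12}) Let $E/F$ be cyclic of prime degree, cut out by a character $\omega$. Base change $\tau\mapsto\tau_E$ and automorphic induction $\AI_{E/F}$ exist for unitary isobaric representations, and correspond to restriction and induction of parameters at all places. For cuspidal $\tau$, the base change $\tau_E$ is cuspidal unless $\tau\cong\tau\otimes\omega$. In that case $\tau_E$ is the sum of a free Galois orbit, and $\tau$ is induced from any member of it. A Galois-invariant cuspidal representation over $E$ descends, uniquely up to twisting by powers of $\omega$.

\item (\cite{KSh}) For unitary cuspidal $\pi$ on $\GL_3$ and $\tau$ on $\GL_2$, there is a unitary isobaric $\pi\boxtimes\tau$ on $\GL_6$ with parameter $\phi(\pi_v)\otimes\phi(\tau_v)$ at every place.
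\end{enumerate}

If $\pi_v$ is an unramified unitary generic representation of $\GL_3(F_v)$ and $a_v=\tr c(\pi_v)$, then \eqref{eqn.nontemp} and the inequality $x+x^{-1}-1\ge x/2$ give
\begin{equation}\label{eqn.size}
q_v^{\nu(\pi_v)}\le\max(1,2|a_v|).
\end{equation}

\part{Preparations}

\chapter{Generalities on weak lifts}\label{ch.weak}

\section{First properties.}

\begin{definition}
Let $\cC(F)$ consist of the unitary cuspidal representations of $\GL_3(\A_F)$ and the isobaric sums of three unitary Hecke characters. By (F3), this class is preserved by solvable base change. Call $\pi\in\cC(F)$ \emph{cyclic} if it is a sum of characters, or if $\pi\cong\pi\otimes\omega$ for some Hecke character $\omega\ne1$.

A \emph{weak lift} (resp.\ \emph{strong lift}) of $\pi$ is an isobaric representation $\Pi$ of $\GL_8(\A_F)$ with $\phi(\Pi_v)\cong\Ad\circ\phi(\pi_v)$ for almost all (resp.\ all) $v$.
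\end{definition}

A weak lift is unique by (F1), and its central character is trivial.

\begin{lemma}\label{lem.cyclic}
A cyclic $\pi$ is tempered everywhere and has a strong lift.
\end{lemma}

\begin{proof}
This is clear for a sum of characters. Otherwise $\omega$ has order $3$ and cuts out a cubic extension $E/F$ with group $\langle\sigma\rangle$. By (F3) we have $\pi=\AI_{E/F}(\chi)$ for a unitary Hecke character $\chi$, and
\[
\omega\boxplus\omega^2\boxplus\AI_{E/F}(\chi/\chi^\sigma)\boxplus\AI_{E/F}(\chi^\sigma/\chi)
\]
is a strong lift.
\end{proof}

\begin{lemma}\label{lem.unitary}
A weak lift $\Pi$ of $\pi\in\cC(F)$ is unitary isobaric. If one of its summands is a Hecke character, then $\pi$ is cyclic.
\end{lemma}

\begin{proof}
Let $\tau\otimes|\det|^e$ be a summand, with $\tau$ unitary cuspidal and $e$ real. Taking the determinant of its Satake parameter shows that $2\nu(\pi_v)\ge|e|$ for almost all $v$. If $e\neq0$, then \eqref{eqn.size} gives $|a_v|^2\ge q_v^{|e|}/4$ for almost all $v$. This contradicts the convergence of $\sum_v|a_v|^2q_v^{-s}$ for $s>1$.

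Suppose now that $\pi$ is cuspidal and that a character $\chi$ is a summand of $\Pi$. By (F1),
\[
L^S(s,\pi\times\pi^\vee\otimes\chi^{-1})=L^S(s,\chi^{-1})L^S(s,\Pi\otimes\chi^{-1})
\]
has a pole at $s=1$, of order at least $2$ if $\chi=1$. Hence $\chi\ne1$ and $\pi\cong\pi\otimes\chi$.
\end{proof}

\section{The finite places.}

\begin{proposition}[cf.\ \cite{GJ}, \cite{Hen09}]\label{prop.ss}
Let $\Pi$ be a weak lift of $\pi\in\cC(F)$. Then $\phi(\Pi_v)^{\ssim}\cong\Ad\circ\phi(\pi_v)^{\ssim}$ at every finite place $v$.
\end{proposition}

Fix $v$, and put $r=\phi(\pi_v)^{\ssim}$ and $R=\phi(\Pi_v)^{\ssim}$. Call an irreducible representation of $W_{F_v}$ \emph{accessible} if it is induced from a representation of dimension at most $2$ of $W_K$, for some finite Galois extension $K/F_v$.

\begin{lemma}\label{lem.gamma}
Let $K/F_v$ be finite Galois, and let $\rho$ be an irreducible representation of $W_K$ of dimension at most $2$. Then $\rho$ has the same multiplicity in $R|_{W_K}$ and in $(\Ad r)|_{W_K}$. In particular, every accessible representation has the same multiplicity in $R$ and in $\Ad r$.
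\end{lemma}

\begin{proof}
The second claim follows from the first by Frobenius reciprocity. The field $K$ is a completion of a solvable Galois extension of $F$ \cite[Lemma 4.1.2]{CHT}, so by base change we may assume that $K=F_v$. There is a unitary cuspidal $\tau$ on $\GL_1$ or $\GL_2$ such that $\phi(\tau_v)$ is an unramified twist of $\rho^\vee$ (for $\GL_2$, see \cite[Proposition 5.1]{Sha90}). Fix a nontrivial character of $\A_F/F$, and put
\[
Q_w(s)=\frac{\gamma(s,\phi(\Pi_w)\otimes\phi(\tau_w))}{\gamma(s,(\Ad\circ\phi(\pi_w))\otimes\phi(\tau_w))}.
\]
Let $S$ be a finite set containing $v$, the archimedean places, and all places at which the lift fails. By (F4), we may compare the functional equations for $(\Pi\boxplus1)\times\tau$ and $(\pi\boxtimes\tau)\times\pi^\vee$. This gives
\begin{equation}\label{eqn.product}
\prod_{w\in S}Q_w(s)=1.
\end{equation}
Twist $\tau$ by a Hecke character of finite order which is trivial at $v$ and highly ramified at the other finite places of $S$. At those places $Q_w$ then has no zeros or poles. The zeros and poles of the archimedean $Q_w$ have bounded imaginary part, whereas $Q_v$ is periodic in the imaginary direction. So $Q_v$ has no zeros or poles.

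The $\gamma$-factor of a parameter depends only on $\phi^{\ssim}$. For an unramified character taking the value $\alpha$ on a uniformizer, it has a simple zero at $q_v^s=\alpha$ and a simple pole at $q_v^s=q_v\alpha$. For any other irreducible representation it is a monomial in $q_v^{-s}$. Let $n(\alpha)$ be the multiplicity of this unramified character in the virtual representation $(R-\Ad r)\otimes\phi(\tau_v)$. We have shown that $n(\alpha)=n(\alpha/q_v)$ for all $\alpha$. Since $n$ has finite support, it vanishes.
\end{proof}

\begin{lemma}\label{lem.cases}
Let $B$ be the sum of the inaccessible constituents of $\Ad r$. If $B\ne0$, there are a quadratic extension $K/F_v$ with character $\eta$ and a three-dimensional representation $\beta$ such that
\begin{enumerate}
\item $B$ is either $\beta$ or $\beta\oplus(\beta\otimes\eta)$, and
\item $\beta|_{W_K}$ is irreducible, and is induced from a character of $W_L$ with $L/F_v$ Galois.
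\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $r$ is reducible. The only possible constituent of dimension greater than $2$ is the adjoint $\beta$ of a two-dimensional summand. If $\beta$ is irreducible, its image is $A_4$ or $S_4$. On $A_4$ it is irreducible and induced from a character of the Klein four-group. So $\beta$ is accessible in the first case and satisfies (2) in the second.

Suppose that $r$ is irreducible and induced from a cubic extension, with Galois closure $L$. The diagonal matrices form a two-dimensional subrepresentation of $\Ad r$. If $[L:F_v]=3$, the off-diagonal matrices form a sum of two representations induced from characters of $W_L$. Each of these is irreducible or a sum of characters, so $B=0$. If $\Gal(L/F_v)=S_3$, the off-diagonal matrices form a representation $\Ind_{W_L}^{W_{F_v}}\xi$ with $\xi$ a character. Let $K$ be the quadratic subfield of $L$, and consider the stabilizer of $\xi$ in $S_3$.
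\begin{itemize}
\item If it is trivial, the induced representation is irreducible and accessible.
\item If it contains $A_3$, then $\xi$ extends to $W_K$, and all constituents have dimension at most $2$.
\item If it has order $2$, then $\xi$ extends in two ways to the Weil group of the cubic field which it fixes. Inducing these extensions gives $\beta\oplus(\beta\otimes\eta)$, and $\beta|_{W_K}=\Ind_{W_L}^{W_K}\xi$ is irreducible.
\end{itemize}

Finally, suppose that $r$ is primitive. Its projective image is a finite solvable primitive subgroup of $\PGL_3(\C)$, hence is $(\Z/3)^2\rtimes Q$ with $Q$ equal to $\Z/4$, $Q_8$ or $\SL_2(\mathbb{F}_3)$ \cite{Bli}. A finite local Galois group is metacyclic modulo a normal subgroup of prime power order. This excludes $\SL_2(\mathbb{F}_3)$, since such a normal subgroup would lie in $(\Z/3)^2$, and $\SL_2(\mathbb{F}_3)$ is not metacyclic. The restriction of $\Ad r$ to $(\Z/3)^2$ is the sum of the eight nontrivial characters, which $Q$ permutes freely. Every constituent is therefore induced from a character of this normal subgroup, and $B=0$.
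\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.ss}]
Let $B'$ be the sum of the inaccessible constituents of $R$. By Lemma \ref{lem.gamma}, we have $R-\Ad r=B'-B$. So $B'$ and $B$ have the same dimension. They also have the same determinant, because $\Pi$ has trivial central character. If $B=0$ we are done.

Otherwise, apply Lemma \ref{lem.gamma} over the field $L$ of Lemma \ref{lem.cases}. It shows that $\beta|_{W_K}$ has the same multiplicity in $B'|_{W_K}$ as in $B|_{W_K}$. Hence $B'$ is a sum of copies of $\beta$ and $\beta\otimes\eta$. Since $\det(\beta\otimes\eta)=\eta\det\beta$, the equality of determinants forces $B'\cong B$ in both cases of (1).
\end{proof}

\section{A rigidity statement at complex places.}

\begin{lemma}\label{lem.rearrange}
Let $\phi=\bigoplus_iz^{a_i}\bar z^{b_i}$ and $\phi'=\bigoplus_iz^{a_i}\bar z^{b_{w(i)}}$ be representations of $\C^\times$, where $w$ is a permutation. Suppose that $|\re(a_i+b_i)|<1$ for all $i$, and that
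\[
\sum_i(a_i-b_i)^2\le\sum_i(a_i-b_{w(i)})^2.
\]
Then $\phi\cong\phi'$.
\end{lemma}

\begin{proof}
All the differences in the display are integers, so $w$ preserves the partition of the indices by the class of $a_i$ in $\C/\Z$. In each class we may subtract a common constant and regard the $a_i$ and $b_i$ as integers. If $a_i>a_j$ within a class, then the inequality $(a_i-a_j)+(b_i-b_j)<2$ forces $b_i\le b_j$. Thus $\phi$ pairs the $a$'s with the $b$'s in opposite order. By the rearrangement inequality, such pairings are exactly those which maximize the sum of squared differences, and they all give the same multiset of pairs.
\end{proof}

\chapter{Triality and positive test functions}\label{ch.local}

In this chapter and the next, $F$ is totally complex. In particular, the $K$-spaces of \cite{MW} have only one component.

\section{The endoscopic groups.}

Let $G=\PGSO_8$ be split and pinned, with maximal torus $T$ and Weyl group $W_G$. Let $\theta$ be a pinned automorphism of order $3$, and put $\widetilde G=G\theta$. Fix an isogeny $\SO_8\to G$, and let $\std:\widehat G=\Spin_8(\C)\to\GL_8(\C)$ be the corresponding representation. Put
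\[
N:T\longrightarrow A:=T/(1-\theta)T,\qquad W:=W_G^\theta.
\]
The groups $T^\theta$, $(1-\theta)T$ and $A$ are split tori, $\widehat A=\widehat T^{\widehat\theta}$, and $W$ is the Weyl group of $G_2$. The weights of $\widehat A$ in $\std$ are the six short roots of $\widehat G^{\widehat\theta}=G_2(\C)$, together with $0$ taken twice.

\begin{proposition}[{\cite[\S3]{Gan}}]
There are three elliptic endoscopic data for $\widetilde G$. Their groups are the split groups $H_1=G_2$, $H_2=\SO_4$ and $H_3=\SL_3$, each with maximal torus $A$. Their $L$-embeddings are the inclusions $\widehat H_j\times W_F\subset\widehat G\times W_F$. One has $\widehat H_2\subset\widehat H_1=\widehat G^{\widehat\theta}$. The roots of $\widehat H_3=\PGL_3(\C)$ are the short roots of $\widehat H_1$, and $\std|_{\widehat H_3}=\Ad$.
\end{proposition}

Dually, the roots of $H_3$ are the long roots of $H_1$. We may therefore regard $H_3$ as the long root subgroup $\SL_3\subset G_2$ containing $A$.

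\section{Transfer on the split torus.}

Orbital integrals are normalized by the square root of the Weyl discriminant, and the term $\Delta_{IV}$ is omitted from transfer factors. Let $f\in C_c^\infty(\widetilde G(F_v))$, and let $a\in A(F_v)$ be strongly $\widetilde G$-regular. By Hilbert's Theorem 90, we can write $a=N(t)$ with $t\in T(F_v)$, and the stable class of $t\theta$ is a single conjugacy class. Let $\Phi_f(a)$ be the orbital integral of $f$ at $t\theta$. It is a $W$-invariant function of $a$.

\begin{lemma}\label{lem.factor}
Let $H$ be one of the $H_j$. The local transfer factors can be normalized, without changing their product, so that the stable orbital integral of a transfer $f^H$ at $a$ is $d_{H,v}\Phi_f(a)$ for a constant $d_{H,v}>0$.
\end{lemma}

\begin{proof}
We first check that $\Delta_v(N(t),t\theta)$ is independent of $t$, using the definition in \cite[\S4]{KS}. Since $T$ is split, we may take the $\chi$-data to be trivial, and then $\Delta_{II}=1$. The term $\Delta_I$ depends only on the torus. For two elements $t,t'$, the relative term $\Delta_{III}$ is the value at $t/t'$ of the character which measures the difference between two embeddings of ${}^LA$ into ${}^LG$, one through ${}^LH$ and one through $\widehat G^{\widehat\theta}\times W_F$. For trivial $\chi$-data both are the inclusion of $\widehat A\times W_F$, so this character is trivial.

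Let $\delta_v$ be the constant value. The canonical adelic transfer factor is $1$ on pairs of rational elements \cite[\S7.3]{KS}. Taking $t\in T(F)$ gives $\prod_v\delta_v=1$. At the places where $\Delta_v$ is normalized as in the fundamental lemma, that lemma compares two nonnegative, nonzero functions on $A(F_v)$, and so $\delta_v>0$. We can now make the finitely many remaining $\delta_v$ positive by rescaling with constants of product $1$.
\end{proof}

We use this normalization from now on. For a character $\chi$ of $A(F_v)$, let $I^H(\chi)$ be the normalized principal series of $H(F_v)$. Let $\widetilde I(\chi)$ be the principal series of $G(F_v)$ induced from $\chi\circ N$, with the natural action of $\theta$ on functions. For a suitable Haar measure, the usual descent formulas and Lemma \ref{lem.factor} give
\begin{equation}\label{eqn.ps}
\tr\widetilde I(\chi)(f)=\int_{A(F_v)}\Phi_f(a)\chi(a)\,da,\qquad
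\tr I^H(\chi)(f^H)=d_{H,v}\tr\widetilde I(\chi)(f).
\end{equation}

Conjugation is a submersion on the strongly regular set. Hence any smooth $W$-invariant function with compact support in the strongly regular part of $A(F_v)$ is equal to $\Phi_f$ for some $f$ supported on the conjugates of the strongly regular part of $T(F_v)\theta$.

\section{Finite places.}

\begin{theorem}[\cite{LMW}, \cite{LW}]\label{thm.fl}
At every finite place $v$, whatever the residue characteristic, the characteristic function of $G(\cO_v)\theta$ has as a transfer a nonzero multiple of the characteristic function of $H(\cO_v)$.
\end{theorem}

By Lemma \ref{lem.factor}, the multiple is positive in our normalization. At the ramified places we use functions of the kind Labesse calls elementary.

\begin{lemma}[cf.\ \cite{Lab}]\label{lem.iwahori}
Let $v$ be finite. For $H\in\{H_1,H_3\}$, fix an Iwahori subgroup $\mathcal I\subset H(F_v)$ and a finite set $\cR_{H,v}$ of irreducible representations of $H(F_v)$. There is an $f\in C_c^\infty(\widetilde G(F_v))$, with transfers $f^H$, such that for both groups and every irreducible $\sigma$,
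\[
\tr\sigma(f^H)=\begin{cases}0&\text{if }\sigma^{\mathcal I}=0,\\
d_{H,v}[W:W_H]\dim\sigma^{\mathcal I}&\text{if }\sigma\in\cR_{H,v}.\end{cases}
\]
\end{lemma}

\begin{proof}
Let $Y=A(F_v)/A(\cO_v)$, and let $C\subset Y$ be the set of lattice points in the open Weyl chamber of $G_2$ which contracts the standard maximal unipotent subgroup. For $\sigma$ irreducible, let $\operatorname{Exp}(\sigma)$ be the multiset of unramified characters in its normalized Jacquet module along the Borel subgroup. This multiset has $\dim\sigma^{\mathcal I}$ elements. Let $X$ be a finite $W$-stable set of characters of $Y$ containing $\operatorname{Exp}(\sigma)$ for all $\sigma$ in the two given sets.

The semigroup $C$ generates $Y$, so distinct characters of $Y$ are linearly independent on $C$. There is therefore a finitely supported function $\varphi$ on $C$ with
\[
\sum_{y\in C}\varphi(y)\chi(y)=1\qquad\text{for all }\chi\in X.
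\]
Extend $\varphi$ to a $W$-invariant function on $Y$ vanishing on the walls, and regard it as a function on $A(F_v)$. Its support is strongly regular. Choose $f$ supported on the conjugates of the strongly regular part of $T(F_v)\theta$, with $\Phi_f=\varphi/\operatorname{vol}A(\cO_v)$. Any norm of such an element has split centralizer. So we may take $f^H$ to be supported on the regular split elements, with orbital integrals $d_{H,v}\Phi_f$.

By Casselman's theorem \cite{Cas}, the normalized character of $\sigma$ at a strictly contracting element of $A(F_v)$ is the trace of that element on the Jacquet module. Away from the walls, the contracting chamber of $H$ is a union of $[W:W_H]$ translates $wC$. The Weyl integration formula gives
\[
\tr\sigma(f^H)=d_{H,v}\sum_{\chi\in\operatorname{Exp}(\sigma)}\ \sum_w\ \sum_{y\in C}\varphi(y)\chi(wy),
\]
and both assertions follow.
\end{proof}

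\section{Complex places.}

Let $K_{H_1}$ be a maximal compact subgroup of $G_2(\C)$ containing the maximal compact subgroup $A_c$ of $A(\C)$. Then $K_{H_3}=K_{H_1}\cap H_3(\C)$ is maximal compact in $H_3(\C)$. For a character $\chi$ of $A(\C)$, put $\mu_\chi=\chi|_{A_c}$. For a representation $U$ of $K_{H_1}$, let $m_U(\mu)$ be the multiplicity of the weight $\mu$ in $U$.

\begin{lemma}\label{lem.complex}
Fix an infinitesimal character $\lambda$ of $G(\C)$ and a finite-dimensional representation $U$ of $K_{H_1}$. There is a $K$-finite $f\in C_c^\infty(\widetilde G(\C))$ such that
\begin{enumerate}
\item $\tr\widetilde I(\chi)(f)=m_U(\mu_\chi)$ whenever $\widetilde I(\chi)$ has infinitesimal character $\lambda$, and
\item for $H\in\{H_1,H_3\}$ and every irreducible $\sigma$ of $H(\C)$ whose infinitesimal character maps to $\lambda$,
\[
\tr\sigma(f^H)=d_{H,v}\dim\Hom_{K_H}(U,\sigma).
\]
\end{enumerate}
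\end{lemma}

\begin{proof}
The characters $\chi$ in (1) form a finite $W$-stable set $X$. By \eqref{eqn.ps} and the remark after it, the distributions $\tr\widetilde I(\chi)$ for $\chi\in X/W$ are linearly independent. They remain so on the dense subspace of $K$-finite functions. Since $m_U$ is $W$-invariant, we can arrange (1).

For $\sigma=I^H(\chi)$ with $\chi\in X$, the identity in (2) follows from \eqref{eqn.ps} and Frobenius reciprocity. Both sides are additive in $\sigma$. As $H(\C)$ is a complex group, every $\sigma$ as in (2) is an integral combination of such principal series in the Grothendieck group.
\end{proof}

\part{The global comparison}

\chapter{The semistable case}\label{ch.semistable}

Call a representation $\pi_v$ of $\GL_3(F_v)$, with $v$ finite, \emph{semistable} if $\phi(\pi_v)^{\ssim}$ is unramified. Equivalently, $\pi_v$ has an Iwahori-fixed vector. This chapter proves the following.

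\begin{proposition}\label{prop.semistable}
Let $F$ be totally complex, and let $\pi\in\cC(F)$ be semistable at every finite place. Then $\pi$ has a weak lift $\Pi$ such that
\begin{enumerate}
\item $\Pi_v$ is unramified at every finite place at which $\pi_v$ is unramified, and
\item $\phi(\Pi_v)\cong\Ad\circ\phi(\pi_v)$ at every complex place.
\end{enumerate}
\end{proposition}

\section{The stabilized trace formula.}

Let $V$ be a sufficiently large finite set of places. Fix an infinitesimal character $\lambda$ of $G(F\otimes\R)$ and a family $c=(c_v)_{v\notin V}$ of semisimple classes in $\widehat G$. A subscript $\lambda,c$ on a distribution denotes the part which is unramified outside $V$ and whose infinitesimal character and Satake parameters map to $\lambda$ and $c$.

\begin{theorem}[{\cite[X.8.1]{MW}, \cite{HD}}]\label{thm.stf}
There are constants $\iota_j>0$ such that, for every $K$-finite $f\in C_c^\infty(\widetilde G(F_V))$,
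\[
I^{\widetilde G}_{\lambda,c}(f)=\sum_{j=1}^3\iota_j\,S^{H_j}_{\lambda,c}(f^{H_j}).
\]
\end{theorem}

Here $I^{\widetilde G}$ is the discrete part of the twisted trace formula. It is a linear combination of twisted characters of $\theta$-stable irreducible automorphic representations of $G(\A_F)$. The stable distributions are defined by the recursion
\begin{equation}\label{eqn.recursion}
S^H(h)=R^H(h)+M^H(h)-\sum_{H'\ne H}\iota(H,H')S^{H'}(h^{H'}).
\end{equation}
In this formula $R^H$ is the trace on the discrete spectrum of $H$, the term $M^H$ is a combination of characters of constituents of representations induced from the discrete spectra of proper Levi subgroups, and $H'$ runs over the proper elliptic endoscopic data of $H$. The recursion respects infinitesimal characters and Satake parameters \cite[\S\S3.1--3.3]{Art}.

We also need Arthur's transfer, in the following form.

\begin{theorem}[{\cite[Theorems 1.5.1, 1.5.2]{Art}, \cite{AGIKMS}, \cite{HD}}]\label{thm.arthur}
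Let $\rho$ be a cuspidal representation of the split group $\SO_{2m}$. There is an isobaric representation $\Pi_0$ of $\GL_{2m}$ whose Satake parameters are those of $\rho$ at almost all places.

Suppose that $\Pi_0$ is unitary isobaric. Then, at each place, $\phi(\Pi_{0,v})$ is the twist of a tempered parameter $\phi_M$ of a Levi subgroup by a positive unramified character. Up to conjugacy by $\mathrm{O}_{2m}$, the component $\rho_v$ is a constituent of the representation induced from the same twist of a member of the packet of $\phi_M$. The tempered packets are disjoint, and the packet of a parameter with values in the maximal torus consists of the constituents of the corresponding principal series.
\end{theorem}

\section{Eliminating the correction terms.}

\begin{lemma}\label{lem.eliminate}
Let $\pi\in\cC(F)$ be non-cyclic, and suppose that $\std(c_v)=\Ad c(\pi_v)$ for all $v\notin V$. Then
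\[
S^{H_1}_{\lambda,c}=R^{H_1}_{\lambda,c},\qquad S^{H_2}_{\lambda,c}=0,\qquad S^{H_3}_{\lambda,c}=R^{H_3}_{\lambda,c}.
\]
\end{lemma}

\begin{proof}
The proper elliptic endoscopic groups of $G_2$ are the split groups $\PGL_3$ and $\SO_4$. The group $\PGL_3$ has none. Those of $\SO_4$ are tori split by quadratic extensions, and those of $\SL_3$ are tori split by cyclic cubic extensions. The proper Levi subgroups of all these groups are split tori or copies of $\GL_2$. Every automorphic representation is a constituent of one induced from a cuspidal representation of a Levi subgroup \cite{Lan}.

If the lemma fails, \eqref{eqn.recursion} therefore shows that $c$ is the image of the Satake parameters of a cuspidal representation of a group $J$ in the list below. We claim that in each case $\std(c)$ belongs to an isobaric representation having a Hecke character as a summand. This contradicts Lemma \ref{lem.unitary}.

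\begin{itemize}
\item $J=\SO_4$, with $\widehat J\subset G_2(\C)$. Then $\std$ is a sum of representations of dimensions $1$, $3$ and $4$. The last is automorphic by Theorem \ref{thm.arthur}. For the second, pull back to a factor $\SL_2$ of the simply connected cover, extend to $\GL_2$, and apply \cite{GJ}.

\item $J=\PGL_3$, with $\widehat J=\SL_3(\C)\subset G_2(\C)$. Then $\std$ is the sum of the standard representation, its dual, and two trivial representations.

\item $J=\GL_2$. Then $\std$ is a sum of representations $\Sym^k\otimes\det^l$ with $k\le2$, so \cite{GJ} applies. One summand is trivial, because $\widehat J$ either lies in $G_2(\C)$ or is a Levi subgroup of $\PGL_3(\C)$.

\item $J$ is a torus split by a cyclic extension $K/F$ of degree at most $3$. By the Langlands correspondence for tori, $\std(c)$ comes from a representation of $W_F$ whose restriction to $W_K$ is a sum of characters. Its constituents are characters, or are induced from characters of $W_K$, so it is automorphic by (F3). If $[K:F]=2$, its image lies in $G_2(\C)$ and one constituent is trivial. Otherwise the zero weight space is a two-dimensional subrepresentation, which must be a sum of characters.\qedhere
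\end{itemize}
\end{proof}

\section{From \texorpdfstring{$\PGSO_8$ to $\GL_8$}{PGSO(8) to GL(8)}.}

\begin{lemma}\label{lem.togl8}
Let $\pi\in\cC(F)$. Let $\Sigma$ be an irreducible automorphic representation of $G(\A_F)$ such that $\std c(\Sigma_v)=\Ad c(\pi_v)$ for almost all $v$. Then $\pi$ has a weak lift $\Pi$, and
\begin{enumerate}
\item if $v$ is finite and $\Sigma_v$ is unramified, then $\Pi_v$ is unramified;
\item if $v$ is complex, then $\Sigma_v$ is an irreducible principal series, induced from a character whose parameter has image $\phi(\Pi_v)$ under $\std$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{Lan}, $\Sigma$ is a constituent of a representation induced from a cuspidal representation $\rho$ of a Levi subgroup $M$. The preimage of $M$ in $\SO_8$ is $M'=\prod_i\GL_{n_i}\times\SO_{2m}$. Pulling cusp forms back to $M'$ gives a cuspidal representation $\rho'=(\bigotimes_i\tau_i)\otimes\rho_0$, each of whose local components occurs in the pullback of $\rho_v$. Let $\Pi_0$ be the transfer of $\rho_0$. Then
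\[
\Pi=\Pi_0\boxplus\mathop{\boxplus}_i(\tau_i\boxplus\tau_i^\vee)
\]
is a weak lift of $\pi$. It is unitary isobaric by Lemma \ref{lem.unitary}, so the second part of Theorem \ref{thm.arthur} applies to $\rho_0$.

In case (1), $\rho_v$ is unramified. The constituents of its pullback are conjugate under $M(F_v)$. Hence each $\tau_{i,v}$ is unramified, and $\rho_{0,v}$ has a vector fixed by some hyperspecial subgroup. By the Iwasawa decomposition, the same holds for the tempered representation from which $\rho_{0,v}$ is induced in Theorem \ref{thm.arthur}. A tempered spherical representation is a constituent of a unitary unramified principal series, so $\phi_M$ is unramified. This proves (1).

In case (2), every parameter has values in a torus. So $\Sigma_v$ is a constituent of the principal series induced from a character $\eta$ as in the statement. For a complex group, this principal series is reducible only if $\eta\circ\alpha^\vee=z^p\bar z^q$ for some coroot $\alpha^\vee$ and nonzero integers $p,q$ of the same sign \cite{Duf}. The exponent of $\eta\circ\alpha^\vee$ is a sum of two exponents of $\Pi_v$, so it lies in $(-1,1)$ by (F2). The exponent $(p+q)/2$ of $z^p\bar z^q$ does not. Hence the principal series is irreducible.
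\end{proof}

\section{The positivity argument.}

\begin{proof}[Proof of Proposition \ref{prop.semistable}]
By Lemma \ref{lem.cyclic} we may assume that $\pi$ is non-cyclic, and in particular cuspidal. Let $V_0$ be the set of finite places at which $\pi$ is ramified.

\emph{Step 1: a cusp form on $\SL_3$.} There is a cusp form in $\pi$, spherical at all finite places outside $V_0$, whose Whittaker function does not vanish on $\SL_3(\A_F)$. Indeed, a local spherical Whittaker function is nonzero at $\operatorname{diag}(\delta^{-1},1,\delta)$, where $\delta$ generates the different, and at the remaining places we may choose the vector freely. Restricting to $\SL_3(\A_F)$, we obtain a cuspidal representation $\tau$ of $H_3$ which is spherical at the finite places outside $V_0$, with $\tau_v\subset\pi_v|_{\SL_3}$ for all $v$.

For $v\in V_0$, the constituents of $\pi_v|_{\SL_3}$ are conjugate under the diagonal torus of $\GL_3$. They therefore have the same exponents, so $\tau_v$ has Iwahori-fixed vectors. At a complex place, $\tau_v$ is a full principal series $I^{H_3}(\chi_v)$.

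Choose $V$ large and containing $V_0$. Let $\lambda$ and $c$ be the images of the infinitesimal character and the Satake parameters of $\tau$.

\emph{Step 2: the test function.} For $H\in\{H_1,H_3\}$, let $\cR_H$ be the set of discrete automorphic representations of $H$ which contribute to $R^H_{\lambda,c}$, have Iwahori-fixed vectors at $V_0$, and are spherical at all other finite places. It is finite, by Harish-Chandra's finiteness theorem, and $\tau\in\cR_{H_3}$. Define $f=\bigotimes_{v\in V}f_v$ as follows.
\begin{itemize}
\item For $v\in V_0$, apply Lemma \ref{lem.iwahori} to the local components of the members of $\cR_{H_1}$ and $\cR_{H_3}$.
\item For finite $v\in V\setminus V_0$, take the characteristic function of $G(\cO_v)\theta$.
\item For complex $v$, apply Lemma \ref{lem.complex} to $\lambda_v$ and to the irreducible representation $U_v$ of $K_{H_1}$ with extremal weight $\mu_{\chi_v}$.
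\end{itemize}
Let $\sigma$ contribute to $R^H_{\lambda,c}$. By the two lemmas and Theorem \ref{thm.fl}, the trace $\tr\sigma_V(f^H)$ is zero if $\sigma\notin\cR_H$, nonnegative if $\sigma\in\cR_H$, and positive if $\sigma=\tau$. Theorem \ref{thm.stf} and Lemma \ref{lem.eliminate} now give
\[
I^{\widetilde G}_{\lambda,c}(f)=\iota_1R^{H_1}_{\lambda,c}(f^{H_1})+\iota_3R^{H_3}_{\lambda,c}(f^{H_3})>0.
\]
Hence there is a $\theta$-stable automorphic representation $\Sigma$ of $G(\A_F)$, with infinitesimal character $\lambda$ and Satake parameters $c$, whose local twisted characters are nonzero on all the $f_v$. In particular, $\Sigma$ is unramified at every finite place outside $V_0$. Lemma \ref{lem.togl8} gives a weak lift $\Pi$ satisfying (1).

\emph{Step 3: the complex places.} Let $v$ be complex. By Lemma \ref{lem.togl8}, $\Sigma_v$ is an irreducible principal series. It is induced from a character $\eta$ of $T(\C)$, whose $W_G$-orbit is $\theta$-stable. A character of $T(\C)$ is given by a triple of vectors in $X^*(T)_\R$, namely its weight on the compact torus and the real and imaginary parts of its continuous parameter. Each orbit has a unique member on which every positive coroot is lexicographically nonnegative. Taking this member, we may assume that $\eta$ is fixed by $\theta$. Then $\eta=\chi\circ N$ for a character $\chi$ of $A(\C)$.

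By Schur's lemma, the twisted character of $\Sigma_v$ is a multiple of $\tr\widetilde I(\chi)$. It is nonzero on $f_v$, so $\mu_\chi$ is a weight of $U_v$ by Lemma \ref{lem.complex}(1). It follows that $\|\mu_\chi\|\le\|\mu_{\chi_v}\|$ for the $W$-invariant norm
\[
\|\mu\|^2=\sum_{\xi}\langle\mu,\xi\rangle^2,
\]
where $\xi$ runs over the weights of $\widehat A$ in $\std$.

Write $\phi(\Pi_v)=\bigoplus_iz^{a_i}\bar z^{b_i}$. Since $\Sigma_v$ has infinitesimal character $\lambda_v$, we have $\Ad\circ\phi(\pi_v)=\bigoplus_iz^{a_i}\bar z^{b_{w(i)}}$ for some permutation $w$. The inequality of norms is exactly the inequality in Lemma \ref{lem.rearrange}, and $|\re(a_i+b_i)|<1$ by (F2). That lemma gives (2).
\end{proof}

\chapter{Descent and the adjoint lift}\label{ch.descent}

\section{Descent of weak lifts.}

\begin{proposition}[{cf.\ \cite[\S3.6]{Ram00}, \cite[Appendix 1]{Kim}}]\label{prop.weak}
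For every number field $F$, every $\pi\in\cC(F)$ has a weak lift.
\end{proposition}

\begin{proof}
Say that $\pi$ has \emph{height at most $h$} if there are primes $p_1,\dots,p_h$ and, for every place $v$, a tower $F_v=K_{v,0}\subseteq\dots\subseteq K_{v,h}$ with the following properties. Each step $K_{v,i}/K_{v,i-1}$ is trivial or cyclic of degree $p_i$. For $v$ finite, $\pi_v$ becomes semistable over $K_{v,h}$, and for $v$ infinite, $K_{v,h}=\C$. We may take the tower to be trivial at almost all places. Since local Galois groups are solvable, every $\pi$ has finite height. We argue by induction on $h$, the case $h=0$ being Proposition \ref{prop.semistable}.

Let $S_0$ be the finite set of places with $K_{v,1}\ne F_v$. Let $\cE$ be the set of cyclic extensions $E/F$ of degree $p_1$ with $E\otimes F_v\cong K_{v,1}$ for all $v\in S_0$. By the Grunwald--Wang theorem, infinitely many members of $\cE$ split at any given finite set of places disjoint from $S_0$. For $E\in\cE$, the representation $\pi_E$ has height at most $h-1$, so it has a weak lift $\Pi(E)$. This lift is Galois-invariant by (F1).

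Fix $E\in\cE$, and let $\tau_1,\dots,\tau_k$ be the distinct cuspidal summands of $\Pi(E)$. Let $\cD$ be the set of unitary isobaric representations over $F$ whose base change is $\Pi(E)$. It is finite by (F3).

Suppose that no member of $\cD$ is a weak lift of $\pi$. For each $\Pi\in\cD$, choose a finite place $v_\Pi\notin S_0$ at which $\Pi$ and $\pi$ are unramified and their Satake parameters fail to match. Choose $E'\in\cE$, different from $E$ and split at every $v_\Pi$, and put $L=EE'$. Only finitely many Hecke characters $\chi$ satisfy $\tau_i\otimes\chi\cong\tau_j$ for some $i,j$. By avoiding finitely many fields $E'$, we can therefore ensure that the $\tau_{i,L}$ are cuspidal and pairwise distinct.

We claim that $\Pi(E')=\Pi_{E'}$ for some $\Pi\in\cD$. We have $\Pi(E')_L=\Pi(E)_L$, since both are weak lifts of $\pi_L$. Let $\tau'$ be a cuspidal summand of $\Pi(E')$. There are two possibilities.
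\begin{itemize}
\item $\tau'_L$ is cuspidal, say $\tau'_L=\tau_{i,L}$. Then $\tau_{i,L}$ is invariant under $\Gal(L/E')$. As the $\tau_{j,L}$ are distinct, $\tau_i$ is invariant under $\Gal(E/F)$, so $\tau_i=\tau_E$ for some $\tau$. Now $\tau_{E'}$ and $\tau'$ have the same cuspidal base change to $L$. After twisting $\tau$ by a character of $\Gal(E/F)$, we have $\tau_{E'}=\tau'$.
\item $\tau'=\AI_{L/E'}(\tau_{i,L})$ for some $i$. Then $\tau'=\tau_{E'}$ for $\tau=\AI_{E/F}(\tau_i)$.
\end{itemize}
Let $\Pi$ be the isobaric sum of these $\tau$. Then $\Pi_{E'}=\Pi(E')$, and $\Pi_E$ is a sum of copies of the $\tau_i$ with the same base change to $L$ as $\Pi(E)$. Since the $\tau_{i,L}$ are distinct, $\Pi_E=\Pi(E)$. This proves the claim.

Finally, apply Proposition \ref{prop.ss} to $\Pi(E')$ at a place above $v_\Pi$. Because $v_\Pi$ splits in $E'$, the Satake parameters of $\Pi$ and $\pi$ do match at $v_\Pi$. This is a contradiction.
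\end{proof}

\section{Proof of the main theorem.}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Let $\Pi$ be the weak lift of Proposition \ref{prop.weak}. It is unique, and it is unitary isobaric by Lemma \ref{lem.unitary}. Choose a totally complex solvable Galois extension $E/F$ over which $\pi$ becomes semistable at every finite place. Then $\Pi_E$ is the weak lift of $\pi_E$, so it has the two properties of Proposition \ref{prop.semistable}.

\emph{Finite places.} By Proposition \ref{prop.ss}, only the monodromy operators remain to be compared. If $\pi_v$ is tempered, then $\Ad\circ\phi(\pi_v)$ is the parameter of a tempered, hence generic, representation. By (F2) this representation is $\Pi_v$. If $\pi_v$ is not tempered, its monodromy operator is zero by \eqref{eqn.nontemp}. Then $\pi_E$ is unramified above $v$, and so is $\Pi_E$. Hence the monodromy operator of $\phi(\Pi_v)$ is also zero.

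\emph{Infinite places.} By Proposition \ref{prop.semistable}(2), the virtual representation
\[
D_v=\phi(\Pi_v)-\Ad\circ\phi(\pi_v)
\]
restricts to zero on $\C^\times$. This settles the complex places. For real $v$, it shows that
\[
D_v=\sum_tn_t\,|\cdot|^t\otimes(1-\sgn),\qquad n_t\in\Z,\quad|\re t|<\tfrac12.
\]
In particular $D_v\otimes\sgn=-D_v$. The lift is now known to be correct at all places which are not real, so \eqref{eqn.product} gives
\[
\prod_{v\text{ real}}\gamma(s,D_v\otimes\chi_v)=1
\]
for every Hecke character $\chi$ of finite order. Compare the trivial character with one which is odd at $v$ and even at the other real places. We find that $\gamma(s,D_v)^2=1$. On the other hand, $\gamma(s,D_v)$ is a constant multiple of $\prod_t\tan(\pi(s+t)/2)^{n_t}$. The numbers $t$ are distinct modulo $\Z$, so this product has order $n_t$ at $s=-t$. Hence all $n_t$ vanish.
\end{proof}

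\part{Arithmetic applications}

\chapter{Towards the Ramanujan conjecture}

Let $\pi$ be unitary cuspidal on $\GL_3(\A_F)$, and put $\Pi=\Ad(\pi)$ and $\nu_v=\nu(\pi_v)$. Let $S$ consist of the archimedean and the ramified places, and write $c_v=c(\pi_v)$ for $v\notin S$.

\section{The exponent \texorpdfstring{$35/148$}{35/148}.}

\begin{theorem}[{\cite[Theorem 2]{BB}}]\label{thm.bb}
Let $\tau$ be a unitary cuspidal representation of $\GL_n(\A_F)$ such that $L(s,\tau,\Sym^2)$ converges absolutely for $\re s>1$. Put $m=n(n+1)/2$. Then at every place the exponents of $\tau_v$ are at most $\frac12-\frac1{m+1}$ in absolute value.
\end{theorem}

We apply this to $\Pi$ in the way that Kim and Sarnak apply it to a symmetric fourth power.

\begin{proof}[Proof of Theorem \ref{thm.ram}]
By Theorem \ref{thm.main} and \eqref{eqn.nontemp}, the largest exponent of $\Pi_v$ is $2\nu_v$ at every place. So $\nu_v<1/4$ by (F2). For $v\notin S$ we have $\tr c(\Pi_v)=|a_v|^2-1$, and \eqref{eqn.size} gives $q_v^{4\nu_v}\ll1+|\tr c(\Pi_v)|^2$. Applying (F1) to $\Pi\times\Pi^\vee$, we obtain
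\begin{equation}\label{eqn.fourth}
\sum_{v\notin S}q_v^{4\nu_v-s}<\infty\qquad\text{for }s>1.
\end{equation}
Let $\tau$ be a cuspidal summand of $\Pi$. The Dirichlet series $L(s,\tau,\Sym^2)$ is majorized term by term by $\prod_v(1-q_v^{4\nu_v-s})^{-36}$, which converges for $s>1$ by \eqref{eqn.fourth}. So Theorem \ref{thm.bb} applies, with $m\le36$. We conclude that $2\nu_v\le\frac12-\frac1{37}=\frac{35}{74}$.
\end{proof}

\section{The density of tempered places.}

We compare a pointwise inequality with the orders of the poles of several $L$-functions, as Ramakrishnan does for $\GL_2$ in \cite{Ram97}. For $g\in\GL_3(\C)$ with eigenvalues $\alpha_i$, put
\[
\Delta(g)=\prod_{i\ne j}(1-\alpha_i/\alpha_j).
\]
Expanding in the eigenvalues gives two identities:
\begin{align}
\tr\Sym^2(\Ad g)&=\tr\Sym^2(g)\cdot\tr\Sym^2(g^{-1}),\label{eqn.id1}\\
\Delta(g)&=16-8\tr\Ad g+3\tr{\textstyle\bigwedge^2}(\Ad g)-\tr\Sym^2(\Ad g).\label{eqn.id2}
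\end{align}

\begin{lemma}\label{lem.pointwise}
Let $v\notin S$. If $\pi_v$ is tempered, then $0\le\Delta(c_v)\le27$. Otherwise $\Delta(c_v)<0$ and $|\tr\Sym^2c_v|^2\ge8/3$.
\end{lemma}

\begin{proof}
In the tempered case, $\Delta(c_v)=\prod_{i<j}|\alpha_i-\alpha_j|^2$. This is at most $27$ by Hadamard's inequality for the Vandermonde determinant.

Otherwise $c_v$ is a scalar of absolute value $1$ times $\operatorname{diag}(x,x^{-1},\zeta)$, with $x>1$ and $|\zeta|=1$. Then
\[
\Delta(c_v)=(1-x^2)(1-x^{-2})\,|1-\zeta x|^2\,|1-\zeta x^{-1}|^2<0.
\]
Put $y=x+x^{-1}>2$ and $k=\re\zeta$. Minimizing a quadratic polynomial in $k$, we find
\begin{align*}
|\tr\Sym^2c_v|^2=|y^2-1+y\zeta+\zeta^2|^2&=4(y^2-1)k^2+2y^3k+y^4-3y^2+4\\
&\ge\frac{(y^2-2)^2(3y^2-4)}{4(y^2-1)}.
\end{align*}
The last expression increases for $y\ge2$, and equals $8/3$ at $y=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.density}]
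By Lemmas \ref{lem.cyclic} and \ref{lem.unitary}, we may assume that no summand of $\Pi$ is a character. For unitary cuspidal $\tau$, the functions $L^S(s,\tau,\Sym^2)$ and $L^S(s,\tau,\bigwedge^2)$ are meromorphic and do not vanish at $s=1$ \cite{Sha97}. Their product is $L^S(s,\tau\times\tau)$, so each has at most a simple pole there. Let $p_+$ and $p_-$ be the orders of the poles of $L^S(s,\Pi,\Sym^2)$ and $L^S(s,\Pi,\bigwedge^2)$ at $s=1$. We distinguish cases by the number of cuspidal summands of $\Pi$.

\emph{One summand.} Here $p_+\le1$. Since $c_v^{-1}$ is conjugate to $\overline{c_v}$, identity \eqref{eqn.id1} gives $\tr\Sym^2(\Ad c_v^n)=|\tr\Sym^2c_v^n|^2\ge0$ for all $n\ge1$. Therefore, as $s\to1^+$,
\[
\sum_{v\notin S}|\tr\Sym^2c_v|^2q_v^{-s}\le\log L^S(s,\Pi,\Sym^2)\le\log\frac1{s-1}+O(1).
\]
By Lemma \ref{lem.pointwise}, the non-tempered places have upper density at most $3/8$.

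\emph{Two summands.} The Rankin--Selberg $L$-function of the two summands is a factor of both $L^S(s,\Pi,\Sym^2)$ and $L^S(s,\Pi,\bigwedge^2)$. Hence $p_-\ge0$ and $p_+-p_-\le2$. Moreover, $L^S(s,\Pi)$ is finite and nonzero at $s=1$. In the logarithms of these three Euler products, the contribution of the higher prime powers stays bounded as $s\to1^+$. Indeed, Theorem \ref{thm.ram} and \eqref{eqn.fourth} give
\[
\sum_vq_v^{8\nu_v-2}\le\sum_vq_v^{4\nu_v-1-2/37}<\infty.
\]
It follows from \eqref{eqn.id2} that
\[
\sum_{v\notin S}\Delta(c_v)q_v^{-s}=(16+3p_--p_+)\log\frac1{s-1}+O(1).
\]
The coefficient is at least $14$. By Lemma \ref{lem.pointwise}, the tempered places have lower density at least $14/27$.

\emph{At least three summands.} One of them is a representation $\tau$ of $\GL_2$. At a non-tempered place $v\notin S$, the eigenvalues of $c(\tau_v)$ lie among $1,1,x^{\pm2},\zeta^{\pm1}x^{\pm1}$, and they are permuted by $\alpha\mapsto\bar\alpha^{-1}$. So they are either $\{1,1\}$ or $\{\alpha,\bar\alpha^{-1}\}$, and in both cases $|\tr c(\tau_v)|\ge2$. Since $L^S(s,\tau\times\tau^\vee)$ has a simple pole at $s=1$, the non-tempered places have upper density at most $1/4$.
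\end{proof}

\end{document}
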